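# Stable and semistable reduction of surfaces in positive and mixed characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove semistable reduction for smooth projective surfaces over complete discretely valued fields with perfect residue field of characteristic $p>5$. We also prove that the moduli stack of stable surfaces is proper over $\mathbb Z[1/30]$. Both results follow from a stable reduction theorem for log canonical surface pairs, valid in every residue characteristic.

## 1. Introduction

Let $K$ be a complete discretely valued field, of any characteristic, whose residue field $k$ has characteristic $p>0$. For a projective $K$-scheme $X$ and a finite extension $L/K$, a *model* of $X_L$ is a flat projective $O_L$-scheme $\mathcal X$ with generic fibre $X_L$. Its special fibre is written $\mathcal X_0$.

**Theorem A (semistable reduction).** *Suppose $k$ is perfect and $p>5$. Let $X$ be a smooth, projective, geometrically connected surface over $K$. For some finite $L/K$, the surface $X_L$ has a regular model whose special fibre is a reduced simple normal crossing divisor.*

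Let $\overline{\mathcal M}_{2,v}$ be the stack of families of stable surfaces of volume $v$ that are $\mathbb Q$-Gorenstein in the sense of Lee and Nakayama [LN]. This means that every reflexive power of the relative canonical sheaf is flat with $S_2$ fibres (Kollár's condition).

**Theorem B (properness).** *The stack $\overline{\mathcal M}_{2,v}$ is proper over $\mathbb Z[1/30]$.*

**Theorem C (stable reduction).** *Suppose $k$ is algebraically closed, with $p$ arbitrary. Let $(X,B)$ be a geometrically integral, geometrically log canonical, projective surface pair over $K$, with $B$ a $\mathbb Q$-divisor and $K_X+B$ ample. For some finite $L/K$ there is a normal model $\mathcal X$ of $X_L$ such that $(\mathcal X,\mathcal B+\mathcal X_0)$ is log canonical and $K_{\mathcal X}+\mathcal B$ is ample, where $\mathcal B$ is the closure of $B_L$. In particular $\mathcal X_0$ is reduced. These properties persist under every further finite base change.*

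For $p\le5$ we do not claim Theorems A and B, nor that $\mathcal X_0$ in Theorem C is $S_2$.

### Previous results

Semistable reduction is known for curves [DM] and in residue characteristic zero [KKMS]. In general, de Jong [dJ] obtains it after replacing $X$ by an alteration. For surfaces, Saito's work on families of curves [Sa] gives results when $p$ is large compared with numerical invariants of $X$; see [Ma] and [BMP, §10]. The semistable minimal model program [Ka94, TY] takes a semistable model as its input.

The stack $\overline{\mathcal M}_{2,v}$ is proper in characteristic zero [KSB, K23]. It is separated and of finite type over $\mathbb Z[1/30]$ [BMP, Cor. 10.2]. Building on Posva [Po], Arvidsson, Bernasconi and Patakfalvi [ABP] proved properness over $\mathbb Z[1/30]$ *assuming* the locally stable reduction conjecture. The obstacle is wild base change at components whose multiplicity is divisible by $p$; see [BP] for recent work on such base changes.

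Our theorems are unconditional, and the bound on $p$ does not depend on the surface. We mention two consequences.

* By [Pa], the coarse moduli space of stable surfaces of volume $v$ is projective over every algebraically closed field of characteristic $p>5$.
* For $p>5$, Theorem A supplies the semistable models assumed in the good reduction criteria for K3 surfaces [Ma, LM].

### Method

For each $L$, the threefold minimal model program gives a log canonical model, possibly with non-reduced special fibre. Its $m$-canonical forms define a lattice, and these lattices converge as $L$ grows. We use boundedness of *surfaces* to prove that the limit is attained at a finite level. This forces the fibre to be reduced.

The limit is described by Temkin's Kähler valuation [Te]; the lattices at finite level correspond to the weight function of [MN]. The limiting argument in §5 was suggested by the continuity of non-archimedean Monge–Ampère measures, but it is purely algebraic. The local analysis in §6 uses ideas of [KSB, Ka94], and §7 follows Kollár's gluing method [K13, Po].

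## 2. Conventions and quoted results

Except in §6.4, $k$ is algebraically closed. Every finite extension $L/K$ is then totally ramified. We write $\pi_L$ for a uniformizer and $v$ for the valuation on $\bar K$. Canonical divisors of models are relative to the base. We use the terminology, adjunction formulas and classification of log canonical (lc) surface singularities in [K13].

**(I)** Threefolds projective over $O_L$ have projective log resolutions [CP, KW]. Let $(\mathcal W,\Delta)$ be a $\mathbb Q$-factorial dlt threefold, flat and projective over $O_L$, with $\operatorname{Supp}\mathcal W_0\subset\lfloor\Delta\rfloor$. Then one can run a terminating $(K_{\mathcal W}+\Delta)$-MMP [TY, §4]. For $p>5$, which suffices for Theorems A and B, this is also in [BMP].

**(II)** A line bundle on a projective $O_L$-scheme is semiample if it is semiample on both fibres [CT, Wi]. On projective $k$-schemes, semiampleness descends along finite universal homeomorphisms [Ke, Lemma 1.4]. A nef log canonical divisor of a projective slc surface pair over $k$ is semiample [Ta].

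**(III)** Consider projective lc surface pairs $(T,\Delta)$ over $k$ with $K_T+\Delta$ ample and coefficients in a fixed DCC set of rational numbers. Their volumes satisfy the DCC. For each fixed volume there is $r$ such that $r(K_T+\Delta)$ is always very ample (Alexeev; see [HK]).

The next three results assume $p>5$ and concern threefolds flat and quasi-projective over $O_L$, along the special fibre.

**(IV)** Lc pairs have projective $\mathbb Q$-factorial crepant dlt modifications, and inversion of adjunction holds for log canonicity [BMP, Cors. 9.21, 10.1].

**(V)** If $(\mathcal W,\Delta)$ is dlt and $D$ is a Weil divisor with $D+\Delta'$ $\mathbb Q$-Cartier for some $0\le\Delta'\le\Delta$, then $\mathcal O(D)$ is Cohen–Macaulay [BK].

**(VI)** If $(\mathcal W,\mathcal W_0)$ is slc, then $\mathcal W_0$ is $S_2$. Hence $\mathcal W$ is Cohen–Macaulay and $\mathcal W_0$ is an slc surface. This is the unconditional main technical result of [ABP].

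## 3. Log canonical models

In §§3–5, $(X,B)$ is a geometrically integral, geometrically lc projective pair of dimension $n$, with $K_X+B$ ample. We assume it has a log resolution over $K$ that remains one over $\bar K$. For surfaces this holds after enlarging $K$.

The *lc model* over $L$ is a normal model $\mathcal X^L$ of $X_L$ such that $(\mathcal X^L,\mathcal B+S)$ is lc and $K_{\mathcal X^L}+\mathcal B+S$ is ample, where $S$ is the *reduced* special fibre. It is unique if it exists. Write
$$\mathcal X^L_0=\sum\mu_iS_i,\qquad \Theta_L=K_{\mathcal X^L}+\mathcal B+S-\mathcal X^L_0 .$$
Let $T_i$ be the normalization of $S_i$, and put $H_i=\Theta_L|_{T_i}$.

We will prove the conclusion of Theorem C in any dimension under two hypotheses.

* **(H1)** The lc model exists over every finite $L/K$.
* **(H2)** There is an integer $r>0$, independent of $L$ and $i$, such that $rH_i$ is numerically equivalent to a very ample divisor.

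**Proposition 3.1.** *Both hypotheses hold when $n=2$.*

*Proof.* Take a log resolution of a model of $(X_L,B_L)$ and its special fibre. As boundary, take the strict transform of $\mathcal B$, together with all exceptional divisors and all components of the special fibre with coefficient one. By (I) we reach a dlt pair $(\mathcal W,\Delta)$ with $K_{\mathcal W}+\Delta$ nef. On the generic fibre this divisor is the pullback of $K_X+B$, so it is semiample there.

Let $S'$ be the $S_2$-ification of $S=(\mathcal W_0)_{\rm red}$. By adjunction, $S'$ with its different is an slc surface pair. At a closed point, the completed local ring of $\mathcal W$ is a three-dimensional domain. Grothendieck's connectedness theorem (SGA 2, XIII, 2.1) shows that the punctured formal neighbourhood in $S$ is connected. Thus $S'\to S$ is a universal homeomorphism.

By (II), $K_{\mathcal W}+\Delta$ is semiample on $S'$, then on $\mathcal W_0$, and then on $\mathcal W$. Its ample model is $\mathcal X^L$. This proves (H1).

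By adjunction, $H_i\sim_{\mathbb Q}K_{T_i}+\Delta_i$ with $(T_i,\Delta_i)$ lc. The coefficients of $\Delta_i$ are $1$ or have the form $(e-1+\sum n_jb_j)/e$. Here $e\ge1$ and $n_j\ge0$ are integers and the $b_j$ are the coefficients of $B$. These numbers form a DCC set, so by (III) the $H_i^2$ lie in a fixed DCC set of positive numbers. Also
$$\sum\mu_iH_i^2=(K_X+B)^2 .$$
Finite sums from such a set again satisfy the DCC. Hence the possible values of $H_i^2$ satisfy both chain conditions, and there are only finitely many. Now (III) gives (H2). ∎

From now on assume (H1) and (H2).

**Lemma 3.2.** *Let $T$ be a normal projective $n$-fold over $k$, let $A$ be very ample, and put $a=A^n$. Let $W\subset H^0(T,\mathcal O(D))$ be a subspace, where $D$ is a Weil divisor with $D\cdot A^{n-1}\le qa$ for an integer $q\ge0$. Then $\dim W\le a\binom{q+n}{n}$. If the ratios of elements of $W$ generate a field of transcendence degree less than $n$, then $\dim W\le a\binom{q+n-1}{n-1}$.*

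*Proof.* For $n=1$ we have $\dim W\le qa+1$, and $\dim W\le1$ in the second case.

For $n>1$, take a general $H\in|A|$, which is a normal variety. Filter $W$ by the order of vanishing $j$ along $H$. Only $0\le j\le q$ can occur, and the $j$-th graded piece is a linear system on $H$ of degree at most $(q-j)a$. Summing the inductive bounds gives the first claim. In the second case $H$ dominates the image of the map defined by $W$, so only $j=0$ occurs. ∎

For $m$ with $mB$ integral and $m(K_X+B)$ very ample, put
$$V=H^0(X,m(K_X+B)),\qquad M_L=H^0(\mathcal X^L,m\Theta_L)\subset V_L .$$

**Lemma 3.3.** *One can choose $m$, independently of $L$, so that for every $L$ and every component $S_i$ there are $\xi_0,\dots,\xi_n\in M_L$ with the following properties. The section $\xi_0$ generates $\mathcal O(m\Theta_L)$ at the generic point of $S_i$, and the residues of $\xi_1/\xi_0,\dots,\xi_n/\xi_0$ in $k(S_i)$ are algebraically independent.*

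*Proof.* Take $m=qr$ and put $a_i=(rH_i)^n\in\mathbb Z_{>0}$. Then $a=\sum\mu_ia_i=r^n(K_X+B)^n$ is independent of $L$. For rational $0\le\lambda\le1$ let
$$M^\lambda=\{\sigma\in M_L:\operatorname{div}\sigma\ge\lambda\mathcal X^L_0\},$$
so that $M^1=\pi_LM_L$. When $\lambda\mu_i\in\mathbb Z$, let $W_{i,\lambda}$ be the quotient of $M^\lambda$ by the sections of order greater than $\lambda\mu_i$ along $S_i$. The graded piece of the filtration at $\lambda$ embeds in $\bigoplus_iW_{i,\lambda}$. Therefore
$$\dim V\le\sum_i\sum_{j=0}^{\mu_i-1}\dim W_{i,j/\mu_i}.$$

Suppose $\sigma$ has nonzero class in $W_{i,\lambda}$. Then $\operatorname{div}\sigma-\lambda\mathcal X^L_0$ restricts to an effective $\mathbb Q$-divisor $G\equiv mH_i$ on $T_i$. Division by $\sigma$ embeds $W_{i,\lambda}$ in $H^0(T_i,\lfloor G\rfloor)$, so Lemma 3.2 applies.

If the conclusion fails for some $i$, the second bound of that lemma applies to $W_{i,0}$. This gives
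$$\dim V\le(a-1)\binom{q+n}{n}+a\binom{q+n-1}{n-1}.$$
But $\dim V\sim aq^n/n!$. So the inequality fails for large divisible $q$, and it does not involve $L$. ∎

We fix such an $m$.

## 4. Valuations of pluricanonical forms

Choose a valued extension $\Omega\supset\bar K$ that is algebraically closed and spherically complete, with value group $\mathbb R$ and residue field $k$. Every norm on a finite-dimensional $\Omega$-vector space has an orthonormal basis [BGR, §2.4.4]. Its unit ball is therefore a *lattice*, that is, a free $O_\Omega$-submodule of full rank. We write $t^\varepsilon$ for an element of $\Omega$ of valuation $\varepsilon$.

Let $X^\circ$ be the smooth locus of $X\setminus\operatorname{Supp}B$. Let $E$ be a finite extension of $K$, or $\bar K$, or $\Omega$. A *chart* over $E$ is a smooth finitely presented $O_E$-scheme $U$ with integral special fibre, together with an open immersion $U_E\hookrightarrow X^\circ_E$.

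The local ring of a chart at the generic point of its special fibre is a valuation ring. Its valuation $y$ extends $v$ and has value group $v(E^\times)$. For a rational $j$-canonical form $\sigma$, put
$$\kappa_y(\sigma)=y(\sigma/\theta^{j}),$$
where $\theta$ generates $\omega_{U/O_E}$ at that point. This depends only on $y$.

Call a real valuation of $E(X)$ *divisorial* if it extends $v$ and its residue field has transcendence degree $n$ over $k$. For $E=\bar K$ or $\Omega$, every divisorial valuation comes from a chart. To see this, lift a separating transcendence basis of the residue field to $u_1,\dots,u_n$. The valuation restricts to the Gauss valuation on $E(u_1,\dots,u_n)$, which is defectless by the stability theorem [Ku]. The value group is divisible and the residue extension is separable. So the valuation ring is essentially étale over the Gauss valuation ring, and it spreads out to a chart.

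Let $\mathfrak D$ be the set of divisorial valuations of $\bar K(X)$. Each has a chart over a finite extension of $K$. We extend $y$ and $\kappa_y$ to $\Omega$ by base change of that chart. For a finite nonempty set $\Sigma$ of divisorial valuations, define the lattice
$$\Lambda_\Sigma=\{\sigma\in V_\Omega:\kappa_y(\sigma)\ge0\text{ for all }y\in\Sigma\}.$$

**Lemma 4.1.**

1. *For nonzero rational functions $g_i$ we have $\kappa_y(d\log g_1\wedge\dots\wedge d\log g_n)\ge0$. Equality holds for suitable $g_i$.*
2. *If all members of $\Sigma$ have charts over $L$, then $\Lambda_\Sigma=(\Lambda_\Sigma\cap V_L)\otimes O_\Omega$.*
3. *For each $\sigma\in V_\Omega$, we have $w(\sigma):=\inf_{y\in\mathfrak D}\kappa_y(\sigma)>-\infty$.*

*Proof.* (1) Each $g_i$ is a constant times a unit of the valuation ring. Étale coordinates give equality.

(2) The reduction of $\Lambda_\Sigma\cap V_L$ modulo $\pi_L$ embeds in the direct sum of the residue fields of the $y\in\Sigma$. So a basis of it remains orthonormal over $\Omega$.

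(3) It suffices to treat $\sigma\in V$. On a log resolution $Y\subset\mathbb P^N_{\bar K}$, the form $\sigma$ has at most logarithmic poles. Hence there is a finite cover of $Y$ by open sets $\{h_\alpha\ne0\}$ on which
$$\sigma=(a_\alpha/h_\alpha)\,(d\log g_{\alpha1}\wedge\dots\wedge d\log g_{\alpha n})^m .$$
We may take all $a_\alpha,h_\alpha$ homogeneous of the same degree. Evaluate $y$ on homogeneous polynomials after dividing by a power of a coordinate of least valuation. Then $y(a_\alpha)$ is bounded below independently of $y$. By the Nullstellensatz, $\min_\alpha y(h_\alpha)$ is bounded above independently of $y$. Now apply (1). ∎

By (3), $\Lambda_\infty=\{\sigma\in V_\Omega:w(\sigma)\ge0\}$ is a lattice.

Let $\Sigma_L\subset\mathfrak D$ consist of all extensions to $\bar K(X)$ of the valuations of the components of $\mathcal X^L_0$, normalized to extend $v$. This set is finite, since a Gauss valuation has finitely many extensions to a finite field extension.

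**Lemma 4.2.**

* (a) *If $y$ has a chart over $L$, then $\kappa_y\ge0$ on $M_L$.*
* (b) $\Lambda_{\Sigma_L}\subset\pi_L^{-m}M_L\otimes O_\Omega$.
* (c) $\Lambda_{\Sigma_L}\cap V_L\subset M_L$.

*Proof.* (a) The chart defines a divisor over $\mathcal X^L$ with uniformizer $\pi_L$. By log canonicity, a section of $m(K_{\mathcal X^L}+\mathcal B+S)$ has a pole of order at most $m$ along it. The elements of $M_L$ are $\pi_L^m$ times such sections.

(b) Choose $L'/L$ over which all members of $\Sigma_L$ have charts. Put $e=[L':L]$ and $\varpi=\pi_{L'}$. Let $A$ be the local ring at the generic point of $S_i$, with uniformizer $s$, and let $\theta$ generate $\omega_{A/O_L}$. The ring
$$A'=A\otimes_{O_L}O_{L'}=\bigoplus_{l=0}^{e-1}A\varpi^l$$
is a Gorenstein domain with relative dualizing module $A'\theta$. The localizations of its normalization $\widetilde A$ are the local rings of the charts above $S_i$. Finite duality gives $\omega_{\widetilde A/O_{L'}}=\mathfrak c\,\theta$, where $\mathfrak c\subset A'$ is the conductor.

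If $f\theta^m\in\Lambda_{\Sigma_L}\cap V_{L'}$, then $f\in\mathfrak c^m\subset A'$. This holds for all $i$. Expanding in the basis $\varpi^l$, we find
$$\Lambda_{\Sigma_L}\cap V_{L'}\subset H^0(\mathcal X^L,m(K_{\mathcal X^L}+\mathcal B))\otimes O_{L'}\subset\pi_L^{-m}M_L\otimes O_{L'} .$$
Now use Lemma 4.1(2).

(c) The element $s^{-1}\varpi^{e-1}$ is not in $A'$, hence not in $\mathfrak c$. So some $y$ above $S_i$ satisfies $\kappa_y(s^{-1}\varpi^{e-1}\theta)\le-v(\varpi)$. Equivalently, $\kappa_y(\pi_L\theta/s)\le0$.

The form $\pi_L\theta/s$ generates $\mathcal O(\Theta_L)$ at the generic point of $S_i$. If $\sigma=f(\pi_L\theta/s)^m\in V_L$ has $\kappa_y(\sigma)\ge0$, then $y(f)\ge0$, so $f\in A$. ∎

## 5. The limit lattice is attained

**Proposition 5.1.** *There is a finite set $\Sigma\subset\mathfrak D$ with $\Lambda_\Sigma=\Lambda_\infty$.*

*Proof.* Fix a basis $e_1,\dots,e_N$ of $V$. For a lattice $\Lambda$, let $\delta(\Lambda)$ be the valuation of the determinant of a basis of $\Lambda$ with respect to the $e_i$. If $\Lambda\subset\Lambda'$, then $\delta(\Lambda)\ge\delta(\Lambda')$, and Cramer's rule gives
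$$t^{\delta(\Lambda)-\delta(\Lambda')}\Lambda'\subset\Lambda .$$

**Step 1: approximation.** For finite $\Sigma\subset\mathfrak D$, the numbers $\delta(\Lambda_\Sigma)$ are bounded above by $\delta(\Lambda_\infty)$. Given $\varepsilon>0$, choose $\Sigma$ for which $\delta(\Lambda_\Sigma)$ is within $\varepsilon$ of their supremum. Then $t^\varepsilon\Lambda_\Sigma\subset\Lambda_{\Sigma'}$ for every finite $\Sigma'\supset\Sigma$, so $t^\varepsilon\Lambda_\Sigma\subset\Lambda_\infty$.

Choose $L$ over which the members of $\Sigma$ have charts and for which $mv(\pi_L)\le\varepsilon$. Lemma 4.2 gives
$$\Lambda_\infty\subset\Lambda_{\Sigma_L}\subset t^{-\varepsilon}M_L\otimes O_\Omega\subset t^{-2\varepsilon}\Lambda_\infty. \tag{1}$$

**Step 2: a uniform estimate.** Let $R=\bigoplus R_d$ be the graded $O_\Omega$-algebra generated by $R_1=\Lambda_\infty$ inside the section ring of $m(K_X+B)$ over $\Omega$. Each $R_d$ is finite free, so $R\otimes k$ has dimension $n+1$. By Noether normalization over $k$ and Nakayama's lemma in each degree, $R$ is finite over a polynomial subring $O_\Omega[s_0,\dots,s_n]$ with $s_j\in R_1$.

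Let $\Xi$ be the set of extensions to $\Omega(X)$ of the Gauss valuation on $\Omega(s_1/s_0,\dots,s_n/s_0)$. It is a finite set of divisorial valuations over $\Omega$.

Let $L$ satisfy (1), let $y\in\Sigma_L$, and take $\xi_0,\dots,\xi_n$ from Lemma 3.3 for the component below $y$. For $a\in R_d\otimes\Omega$, put $\hat y(a)=y(a/\xi_0^d)$. Since $\hat y\ge0$ on $M_L$, (1) gives
$$\hat y\ge-d\varepsilon\quad\text{on }R_d. \tag{2}$$
Call a polynomial over $O_\Omega$ *primitive* if one of its coefficients is a unit.

*Claim.* For each primitive homogeneous $f\in O_\Omega[s_0,\dots,s_n]$ there is a constant $C_f$, independent of $\varepsilon$, $L$ and $y$, with $|\hat y(f)|\le C_f\varepsilon$.

By Nakayama's lemma and finiteness, the module $(R/fR)_j$ is generated by $O(j^{n-1})$ elements. Fix $j\ge\deg f$ for which it is generated by fewer than $\binom{j+n}{n}$ elements. By (1), the elements $t^\varepsilon\xi_i$ lie in $R_1$. Their $\binom{j+n}{n}$ monomials of degree $j$ therefore satisfy a primitive linear relation in $(R/fR)_j$: lift them to a free module of smaller rank and rescale a relation there. Thus
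$$P(t^\varepsilon\xi_0,\dots,t^\varepsilon\xi_n)=fa$$
for a primitive form $P$ of degree $j$ and some $a\in R_{j-\deg f}$.

The residues of the $\xi_i/\xi_0$ are algebraically independent, so the left side has $\hat y$-value exactly $j\varepsilon$. By (2), $-j\varepsilon\le\hat y(f)\le2j\varepsilon$. This proves the claim.

**Step 3: $\Lambda_\Xi\subset\Lambda_\infty$.** Let $0\ne\sigma\in V_\Omega$. Choose $\varepsilon_\nu\to0$ and corresponding fields $L_\nu$. By (1), there are $y_\nu\in\Sigma_{L_\nu}$ with
$$\kappa_{y_\nu}(\sigma)\le w(\sigma)+2\varepsilon_\nu .$$

Take limits along a nonprincipal ultrafilter. For each nonzero homogeneous $a\in R\otimes\Omega$, the limit of $\hat y_\nu(a)$ is greater than $-\infty$ by (2). It is also less than $+\infty$. Indeed, by integrality $a$ divides a nonzero form in the $s_j$, and the claim applies to a scalar multiple of that form.

Hence $x=\lim y_\nu$ is a real valuation of $\Omega(X)$. By the claim it extends the Gauss valuation, so $x\in\Xi$.

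By Lemma 4.1(1), we can write $\sigma=h\,(d\log g_1\wedge\dots\wedge d\log g_n)^m$ with $\kappa_x(\sigma)=x(h)$. The same lemma gives $y_\nu(h)\le\kappa_{y_\nu}(\sigma)$. In the limit, $\kappa_x(\sigma)\le w(\sigma)$. This proves the inclusion.

**Step 4: descent to a finite extension.** Choose a basis $\sigma_1,\dots,\sigma_N$ of $\Lambda_\Xi$. For each $x\in\Xi$, choose a chart with a volume form $\theta_x$ on which all $\sigma_i/\theta_x^m$ are regular. Their reductions are $N$ linearly independent functions on the disjoint union of the special fibres. So there are $N$ points of this union at which their matrix of values is invertible.

Lift these points to $O_\Omega$-sections $P_j$ of the corresponding charts $(U_j,\theta_j)$. Put
$$\ell_j(\sigma)=(\sigma/\theta_j^m)(P_j),\qquad D=\det(\ell_j(e_i)).$$
Then $v(D)=-\delta(\Lambda_\Xi)\le-\delta(\Lambda_\infty)$.

The smooth schemes $U_j$, their sections and volume forms, and the open immersions into $X^\circ$ descend to a finitely generated $O_K$-subalgebra $A\subset O_\Omega$. By excellence we may take $A$ normal. Write $\pi=\pi_K$; then $D\in A[1/\pi]$.

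Let $a/b$, with $b>0$, be the minimum of $\operatorname{ord}_F(D)/\operatorname{ord}_F(\pi)$ over the components $F$ of $V(\pi)\subset\operatorname{Spec}A$. By normality $D^b/\pi^a\in A$, so $v(D)\ge(a/b)v(\pi)$. The function $D^b/\pi^a$ is nonzero at some closed point of $V(\pi)$. By flatness, there is a point $\varphi:A\to O_L$ through that closed point, with $L/K$ finite. Consequently
$$v(\varphi(D))=(a/b)v(\pi)\le v(D).$$

Specialize the $U_j$ along $\varphi$, keeping only the component of each special fibre that meets the section. We obtain charts over $L$; let $\Sigma\subset\mathfrak D$ be their valuations. The specialized functionals $\ell_j$ are integral on $\Lambda_\Sigma\cap V_L$. Therefore
$$\delta(\Lambda_\Sigma)\ge-v(\varphi(D))\ge\delta(\Lambda_\infty).$$
Since $\Lambda_\infty\subset\Lambda_\Sigma$, the two lattices are equal. ∎

### Proof of Theorem C

Choose $L_0$ over which the members of $\Sigma$ have charts, and put $\Lambda=\Lambda_\infty\cap V_{L_0}$. Let $\Sigma^+\subset\mathfrak D$ consist of the valuations whose centre on the closure of $X_{L_0}$ in $\mathbb P(\Lambda)$ has dimension $n$. This set is finite, by Noether normalization as in Step 2. Enlarge $L_0$ so that its members also have charts over $L_0$.

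Let $L\supset L_0$. Lemma 4.2(a) and (c) give
$$M_L\subset\Lambda_\Sigma\cap V_L=\Lambda_\infty\cap V_L\subset\Lambda_{\Sigma_L}\cap V_L\subset M_L .$$
Thus $M_L=\Lambda\otimes O_L$, and Lemma 3.3 shows that $\Sigma_L\subset\Sigma^+$. So the valuation of every component of $\mathcal X^L_0$ has a chart over $L$. Hence $\mathcal X^L_0$ is reduced.

Lemma 4.2 holds equally for every multiple $jm$ of $m$. It gives
$$H^0(\mathcal X^L,jm\Theta_L)=\{\sigma\in H^0(X_L,jm(K_X+B)):\kappa_y(\sigma)\ge0\text{ for all }y\in\Sigma^+\}.$$
By Lemma 4.1(2), the right side commutes with extension of $L$. Taking Proj, we get $\mathcal X^{L'}=\mathcal X^L\otimes O_{L'}$ for every finite $L'/L$. Together with Proposition 3.1, this proves Theorem C. ∎

## 6. Semistable reduction

Let $p>5$, and let $X$ be as in Theorem A. We freely replace the base ring $O$, with uniformizer $\pi$, by finite extensions.

### 6.1. Extracting roots of the uniformizer

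Apply Theorem C to $(X,\frac12H)$, with $H$ a smooth, sufficiently ample curve. By (IV), the resulting pair has a $\mathbb Q$-factorial dlt modification $\mathcal Y$. Its generic fibre is $X$, because $(X,\frac12H)$ is klt. With $S=(\mathcal Y_0)_{\rm red}$, the pair $(\mathcal Y,S)$ is dlt.

For a normalized finite base change $g:\mathcal Y'\to\mathcal Y$, define $\Gamma'$ by
$$g^*(K_{\mathcal Y}+S-\mathcal Y_0)=K_{\mathcal Y'}+\Gamma'-\mathcal Y'_0 .$$
Adding the pullback of the horizontal boundary gives a pair crepant to the base change of the stable model. Theorem C therefore implies:

**(∗)** All discrepancies of $(\mathcal Y',\Gamma')$ are at least $-1$, for every finite base change.

**Lemma 6.1.** *Let $\ell$ be prime, and consider the base change $\rho^\ell=\pi$. Let $F$ be a vertical divisor over $\mathcal Y$ of discrepancy $-1$ for $(\mathcal Y,S)$. Write $\pi=us^\mu$ in its local ring $A$, with $s$ a uniformizer and $u$ a unit.*

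*Every divisor above $F$ has discrepancy $-1$ for $(\mathcal Y',\Gamma')$ and multiplicity $\mu/\gcd(\mu,\ell)$. If $\ell=p$, there is exactly one such divisor, and its residue extension is purely inseparable. If $\ell=p$ divides $\mu$, the residue of $u$ is not a $p$-th power.*

*Proof.* Let $\theta$ generate $\omega_{A/O}$. The pullback of $K_{\mathcal Y}+S-\mathcal Y_0$ is generated at $F$ by $\pi\theta/s$.

Suppose $\ell\nmid\mu$. The normalization of $A[\rho]$ is a DVR with the same residue field, in which $s$ and $\rho$ have orders $\ell$ and $\mu$. Let $s'$ be a uniformizer, and let $c$ generate the conductor. Then $c$ has order $(\ell-1)(\mu-1)$, and $c\theta$ generates the dualizing module. Both $\rho c/s'$ and $\pi/s$ have order $\ell(\mu-1)$, so the discrepancy is $-1$.

Suppose $\ell\mid\mu$. Put $z=\rho/s^{\mu/\ell}$. The ring $A^\natural=A[z]/(z^\ell-u)$ has relative dualizing module generated by $\rho^{\ell-1}\theta$. So the crepant boundary on its normalization is the conductor plus $\operatorname{div}(s)$. By (∗), $A^\natural$ is normal and $A^\natural/(s)$ is reduced. All the assertions follow. ∎

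In particular, $\Gamma'$ is the reduced special fibre and $\mathcal Y'$ again satisfies (∗). The proof used only (∗), so the lemma can be iterated.

Let $N=N'p^e$, with $p\nmid N'$, be the least common multiple of the multiplicities of $\mathcal Y_0$. Let
$$\mathcal Y_2\to\mathcal Y_1\to\mathcal Y$$
be the normalized base changes by $\pi^{1/N}$ and $\pi^{1/N'}$.

The special fibre $Z$ of $\mathcal Y_2$ is reduced, and $(\mathcal Y_2,Z)$ is lc. Since the generic fibre is smooth, $\mathcal Y_2$ is klt. By (V), all $\omega_{\mathcal Y_2}^{[j]}$ are Cohen–Macaulay. Hence $Z$ is slc and
$$\omega_{\mathcal Y_2}^{[j]}|_Z=\omega_Z^{[j]}\quad\text{for all }j. \tag{3}$$

### 6.2. Local structure

For a rational convex polyhedron $Q\subset\mathbb R^2$ with integral vertices, put
$$R_Q=O[\pi^a\chi^u:\ (a,u)\in\mathbb Z\times\mathbb Z^2,\ a+\langle u,\cdot\rangle\ge0\text{ on }Q].$$
A closed point of a model is *toric of type $Q$* if its completed local ring is that of $\operatorname{Spec}R_Q$ at a point of the closed orbit. We allow $Q$ to be a point, a segment, a triangle or a half-strip.

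For example, let a finite diagonalizable group scheme act diagonally on $O[[s,t,z]]/(st-\pi^j)$, fixing $st$. The ring of invariants is toric of half-strip type: it corresponds to $[0,j]\times[0,\infty)$ with a finer lattice.

A closed point is *of isolated type* in either of the following cases.

* **Type $A(r,d)$.** The completed local ring is $\big(O[[x,y,z]]/(xy-g(z^r))\big)^{\mu_r}$, with weights $(a,-a,1)$ and $\gcd(a,r)=1$. Here $g$ is a Weierstrass polynomial of degree $d\ge1$, and $d\ge2$ if $r=1$.
* **Type $D_n$ or $E_n$.** The special fibre has that rational double point.

In type $A(r,d)$, smoothness of the generic fibre forces the roots of $g$ to be distinct, and nonzero if $r>1$.

Call a model *good* if its special fibre is reduced with normal components, and every closed point is toric or of isolated type. Goodness is preserved by finite base change.

**Proposition 6.2.** *The model $\mathcal Y_2$ is good.*

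*Proof.* Let $P'\in Z$ be a closed point above $P\in\mathcal Y$.

**Triple points.** Suppose $P$ is a zero-dimensional stratum of $S$. Then $\mathcal Y$ is regular at $P$, and $\pi=ux^ay^bz^c$ in local parameters.

If $p$ divided $a$, $b$ and $c$, the exceptional divisor of the blow-up of $P$ would contradict the last assertion of Lemma 6.1. Indeed, the relevant residue would be the $p$-th power $u(P)(y/x)^b(z/x)^c$.

So $u$ can be absorbed into a variable in the completion, and $\gcd(a,b,c)$ is prime to $p$. The normalization of $x^ay^bz^c=\rho^N$ is then a disjoint union of toric germs of triangle type. The three branches of the fibre lie over different components of $S$.

**At other points, the normalization of $Z$ with its conductor is plt.** Let $S_1$ be the reduced special fibre of $\mathcal Y_1$, and let $\Delta_1$ be the different on its normalization $S_1^\nu$.

If $G$ is an effective Cartier divisor near $P$ containing no stratum of $S$, then $(\mathcal Y,S+\varepsilon G)$ is lc for small $\varepsilon$. This persists under the tame cover $\mathcal Y_1\to\mathcal Y$ and under adjunction. Varying $G$, we see that $(S_1^\nu,\Delta_1)$ is plt above $P$, and that $\lfloor\Delta_1\rfloor$ lies over double curves of $S$.

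By Lemma 6.1, $Z^\nu\to S_1^\nu$ is a universal homeomorphism. Let $(T',D')$ be a henselian germ of $Z^\nu$ with its conductor above $P'$, and let $(T,D)$ be its image. A double curve of $Z$ has two geometric branches, so its image in $S_1$ does too. Hence $D\le\lfloor\Delta_1\rfloor$, and $(T,D)$ is plt.

Suppose $(T',D')$ is not plt. By the classification of lc germs, the index of $K_{T'}+D'$ divides $12$, so it is prime to $p$. The index one cover $(\widetilde T',\widetilde D')$ either has two boundary branches, or is a simple elliptic or cusp singularity.

By topological invariance of the étale site, this cover corresponds to a tame cover $(\widetilde T,\widetilde D)$ of $(T,D)$, étale off the closed point. The two covers are universally homeomorphic. The pair $(\widetilde T,\widetilde D)$ is plt, so $\widetilde D$ has at most one branch. This excludes the first case.

Moreover, $\widetilde T$ is rational and has finite class group. So its punctured spectrum has connected cyclic étale covers of only finitely many degrees prime to $p$. A simple elliptic or cusp singularity has such covers of every degree prime to $p$, coming from the exceptional elliptic curve or cycle. This excludes the second case.

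Thus $(T',D')$ is plt. By going down, each double curve of $Z$ lies on two components mapping to different components of $S$. Since $Z$ is $S_2$, two possibilities remain at $P'$: either $Z$ has exactly two branches, or it is normal and klt.

**Two branches.** Each normalized branch is formally a toric pair $(\mathbb A^2,\{x=0\})/\mu_r$, with different $1-1/r$ [K13, §3.3]. The two values of $r$ agree because $K_Z$ is $\mathbb Q$-Cartier. The toric coordinates on the two boundary curves can be matched, since they are primitive characters. Therefore
$$\widehat{\mathcal O}_{Z,P'}=\big(k[[x,y,z]]/(xy)\big)^{\mu_r},$$
with weights $(a,b,1)$ prime to $r$. The ring $k[[x,y,z]]/(xy)$ is an index one cover.

By (3), this cover lifts to an index one cover of $\mathcal Y_2$. The lift is a flat $\mathbb Z/r$-graded deformation. After a homogeneous change of coordinates, its equation is $xy=\pi^jg(z)$, with $j>0$ and $\pi\nmid g$.

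The branch $\{y=\pi=0\}$ supports a Cartier divisor, because the components of $S$ are $\mathbb Q$-Cartier. If $g$ were not a unit, this branch would meet the surface $\{x=g=0\}$ in a single point, contrary to Krull's theorem. So $g$ is a unit, and $P'$ is toric of half-strip type.

**A klt point.** Let $r$ be the index. For a suitable generator of $\omega_Z^{[r]}$, the index one cover of $Z$ is smooth or a rational double point [Ka99]. Lift it using (3). The $\mu_r$-action on the lift is free off the closed point.

If the lift is smooth, then $r=1$, since otherwise there would be a fixed section. In the remaining case the lift is $O[[x,y,z]]/(F)$, with $x,y,z,F$ homogeneous. If $r=1$, the point is of isolated type, by the splitting lemma and Weierstrass preparation in the $A$ case.

Suppose $r>1$. Then $F$ is invariant, since otherwise $x=y=z=0$ would be a fixed section. The weight of each variable is prime to $r$: otherwise a subgroup would fix a positive-dimensional locus such as $y=z=F=0$.

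If $r>2$, the reduction $\bar F$ contains no square of a variable, so it contains, say, $xy$. If $r=2$, then $\bar F$ has no cubic terms. As it defines a rational double point, its quadratic part has rank at least two. In both cases, the homogeneous splitting lemma and Weierstrass preparation give the form $xy-g(z^r)$.

In every case the branches of $Z$ at $P'$ are normal and belong to distinct components. ∎

### 6.3. Resolving a good model

We first remove the points of isolated type. Well-order the types as follows: the $A(1,d)$ by $d$; then the $A(r,d)$ with $r>1$, lexicographically; then the $D_n$ by $n$; then $E_6,E_7,E_8$. It suffices to replace one such point, after a base change, by finitely many points of smaller type, while keeping the model good.

**Equations.** In type $A$, extend the base so that $g$ splits. If $r=1$, translate $z$ so that one root is zero. For $p>5$, the other rational double points have their usual equations [Ar]. By versality, the total space is then given by $x^2+g(y,z)=0$, with $g$ as follows.

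| Type | $g$ |
|---|---|
| $D_n$ | $y^2z+z^{n-1}+cy+\sum_{i\le n-2}b_iz^i$ |
| $E_6$ | $y^3+z^4+y\sum_{i\le2}a_iz^i+\sum_{i\le2}b_iz^i$ |
| $E_7$ | $y^3+yz^3+y\sum_{i\le1}a_iz^i+\sum_{i\le4}b_iz^i$ |
| $E_8$ | $y^3+z^5+y\sum_{i\le3}a_iz^i+\sum_{i\le3}b_iz^i$ |

In all types the equation is $F_0+\sum c_i\phi_i$. Here $F_0$ is homogeneous of weight $h$ for positive integral weights $(\alpha,\beta,\gamma)$, and the $\phi_i$ are monomials of weights $w_i<h$. The $c_i$ lie in the maximal ideal and are not all zero.

After a base change, choose $\varpi\in O$ with
$$v(\varpi)=\min_i\frac{v(c_i)}{h-w_i},$$
and put $c_i'=c_i/\varpi^{h-w_i}$. All $c_i'$ are integral, and at least one is a unit.

**The weighted blow-up.** Blow up $(x,y,z,\varpi)$ with weights $(\alpha,\beta,\gamma,1)$ and divide by $\mu_r$. This is the blow-up of an ideal primary to the closed point, so it defines a projective modification of the model.

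Explicitly, it is the quotient by $\mathbb G_m\times\mu_r$ of
$$st=\varpi,\qquad F_0(x,y,z)+\sum c_i't^{h-w_i}\phi_i(x,y,z)=0,\qquad(x,y,z,t)\ne0,$$
where $s$ and $t$ have weights $-1$ and $1$. The special fibre is reduced, and it has one new component, $s=0$.

The points with $s=t=0$ are toric of half-strip type.

* In type $A$, they lie in the charts $x\ne0$ and $y\ne0$, where the second equation eliminates one variable.
* In types $D$ and $E$, let $\mu_e\subset\mathbb G_m$ be the stabilizer of the point. Set a Laurent monomial of weight $e$ in the nonzero coordinates equal to $1$. Since $F_0=0$ is smooth off the origin, this slice is smooth of relative dimension one over $O[s,t]/(st-\varpi)$. Its quotient by $\mu_e$ has the required form.

It remains to examine the chart $t=1$, with equation $F_0+\sum c_i'\phi_i=0$.

*Type $A(1,d)$.* The reduced roots are not all equal, so $d$ drops at every new singular point.

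*Type $A(r,d)$ with $r>1$.* Some reduced root is nonzero. So the origin, if it lies on the fibre, has type $A(r,d')$ with $d'<d$. Where $z\ne0$, the quotient has an equation $x'y'=g'(w)$ with $w=z^r$, which gives only types $A(1,d'')$. All other points are smooth.

*Types $D$ and $E$.* The new singularities are rational double points, because scaling makes the new surface a small deformation of $F_0=0$. Those not of type $A$ occur where the reduced polynomial $\bar g$ has multiplicity three.

For $D_n$, multiplicity three forces $y=z=\bar c'=0$. The type is then $D_{n'}$ with $n'<n$.

For the $E$ types, write $\bar g=y^3+a(z)y+b(z)$. A point of type $E$ requires $y=0$, $\operatorname{ord}a\ge3$ and $\operatorname{ord}b\ge4$. Type $E_8$ requires $\operatorname{ord}a\ge4$ and $\operatorname{ord}b\ge5$. We read the following from the table, using $p>5$.

* In the $E_6$ family, a point of type $E$ forces all $\bar c_i'=0$.
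* In the $E_7$ family, a point of type $E$ forces $a=z^3$ and $b=\bar b_4'z^4\ne0$, which is type $E_6$.
* In the $E_8$ family, a point of type $E_8$ forces all $\bar c_i'=0$.

So the types always decrease, and we reach a good model all of whose points are toric.

**The toric points.** A Gorenstein point of half-strip type is also of segment type. The other half-strip points are isolated non-Gorenstein points, so there are finitely many. Their half-strips have lattice width at least two.

Star subdivision at an interior lattice point replaces such a half-strip by a triangle and two narrower half-strips. It is the blow-up of an ideal primary to the point. Repeating this, we may assume that all types $Q$ are bounded.

The model is now log regular for the log structure defined by its special fibre. This log structure is Zariski, because the components are normal. The associated complex consists of lattice triangles and their faces.

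Perform star subdivisions at all remaining lattice points. This gives a projective modification that does not change the generic fibre [KKMS, Kato, Ni]. All vertices are integral, so the special fibre is reduced. A lattice triangle with no further lattice points is unimodular, by Pick's formula. Hence the model is regular with simple normal crossing fibre.

This proves Theorem A for algebraically closed $k$.

### 6.4. Perfect residue fields

Apply the preceding result over the completed maximal unramified extension of $K$. By Krasner's lemma, and because purely inseparable extensions are generated by roots of a uniformizer, the resulting base ring is the completion of $O_L^{\rm sh}$ for some finite $L/K$.

Artin approximation over this excellent henselian DVR gives a flat projective model of $X$ over $O_L^{\rm sh}$ with the same reduction modulo $\pi_L^2$. That reduction determines both regularity and the special fibre. Finally, the model descends to a finite unramified extension of $O_L$. This completes the proof of Theorem A. ∎

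## 7. Properness

The stack $\overline{\mathcal M}_{2,v}$ is separated and of finite type over $\mathbb Z[1/30]$. So it suffices to extend a stable surface $X/K$ after a finite extension, with $K$ complete and $k$ algebraically closed. Residue characteristic zero is known [K23], so assume $p>5$.

Extend $K$ so that the following data for $X_{\bar K}$ are defined over $K$: the components of its normalization $\bar X$, the components of the conductor $D\subset\bar X$, and the points of the different on the smooth curve $D^\nu$. The gluing involution $\tau$ of $D^\nu$ preserves the different.

After a further extension, Theorem C gives a model $(\bar{\mathcal X},\mathcal D)$ of $(\bar X,D)$. By adjunction, $\mathcal D^\nu$ with its different is the lc model of its generic fibre, and it has reduced special fibre. By uniqueness, $\tau$ extends to $\mathcal D^\nu$.

The components of the different with coefficient one are disjoint sections in the smooth locus of $\mathcal D^\nu$. Call them *marked*.

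### Gluing

The double $\bar{\mathcal X}\sqcup_{\mathcal D}\bar{\mathcal X}$, together with its special fibre, is an slc pair. Its structure sheaf is $\mathcal O\oplus\mathcal O(-\mathcal D)$ as a module on $\bar{\mathcal X}$. By (VI) both summands are Cohen–Macaulay, so $\mathcal D$ is $S_2$.

Also, $\mathcal D$ is regular at the generic points of its special fibre. Hence $\mathcal D$ is obtained from $\mathcal D^\nu$ by identifying the pairs of marked sections over the nodes of $D$.

Form $\mathcal C$ from $\mathcal D^\nu/\tau$ by identifying those marked sections that have the same image in $X$. There is a finite map $\mathcal D\to\mathcal C$. Let $\mathcal X$ be the $S_2$-ification of the pushout $\bar{\mathcal X}\sqcup_{\mathcal D}\mathcal C$. It is demi-normal, with generic fibre $X$ and normalization $\nu:\bar{\mathcal X}\to\mathcal X$.

For sufficiently divisible even $j$, the line bundle $\mathcal O(j(K_{\bar{\mathcal X}}+\mathcal D))|_{\mathcal D^\nu}$ descends to $\mathcal D^\nu/\tau$. Residues trivialize it along the marked sections, compatibly with all identifications. So it descends to $\mathcal C$, and patching gives a line bundle on $\mathcal X$. By [K13, Prop. 5.8], this bundle is $\omega_{\mathcal X}^{[j]}$.

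Thus $K_{\mathcal X}$ is $\mathbb Q$-Cartier and ample, and $(\mathcal X,\mathcal X_0)$ is slc. By (VI), $\mathcal X_0$ is a stable surface.

### Kollár's condition

It remains to show that every $\omega_{\mathcal X}^{[j]}$ has depth three at every closed point $P$.

**Case 1: $(\bar{\mathcal X},\mathcal D)$ is plt above $P$.** By (V), the sheaves
$$\mathcal F_j=\mathcal O(j(K_{\bar{\mathcal X}}+\mathcal D))\quad\text{and}\quad\mathcal O(j(K_{\bar{\mathcal X}}+\mathcal D)-\mathcal D)$$
are Cohen–Macaulay. Their quotient $\mathcal G_j$ therefore has depth two. So it equals $\mathcal O_{\mathcal D}(jK_{\mathcal D}+\lfloor j\operatorname{Diff}\rfloor)$, as one checks in codimension one on the normal surface $\mathcal D$.

By [K13, Prop. 5.8], $\omega_{\mathcal X}^{[j]}$ consists of the sections of $\nu_*\mathcal F_j$ whose residue has $\tau$-eigenvalue $(-1)^j$. Since $2$ is invertible, $\nu_*\mathcal F_j/\omega_{\mathcal X}^{[j]}$ is a direct summand of $\nu_*\mathcal G_j$. The depth lemma gives the claim.

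**Case 2: an lc centre of $(\bar{\mathcal X},\mathcal D)$ of codimension at least two passes through a point above $P$.** This centre is a horizontal curve. Then $P$ is an lc centre of $\mathcal X_0$. Otherwise, inversion of adjunction would allow us to add a small multiple of a general Cartier divisor containing that curve and remain lc, which is impossible.

Write the index of $K_{\mathcal X}$ at $P$ as $rp^a$, with $p\nmid r$. Take the local cyclic cover $\widetilde{\mathcal X}$ of degree $r$ associated with $p^aK_{\mathcal X}$. It is tame and étale in codimension one, on both $\mathcal X$ and $\mathcal X_0$. By (VI), $\widetilde{\mathcal X}_0$ is an slc surface. Its index is a power of $p$, and the point above $P$ is an lc centre.

At a zero-dimensional lc centre, the index of an slc surface divides $12$. In the normal case this is the classification used in §6.2. In the non-normal case, twice the log canonical divisor is Cartier on each normalized branch, and generators with residue one can be glued.

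So $\widetilde{\mathcal X}_0$ is Gorenstein, and hence so is $\widetilde{\mathcal X}$. Each $\omega_{\mathcal X}^{[j]}$ is a direct summand of the pushforward of $\omega_{\widetilde{\mathcal X}}^{\otimes j}$, so it is Cohen–Macaulay.

Thus $\mathcal X\to\operatorname{Spec}O_L$ is a $\mathbb Q$-Gorenstein family of stable surfaces extending $X_L$. This proves Theorem B. ∎
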